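\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\grid}{\mathrm{grid}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\C}{\mathcal{C}}

\title{Model Checking Is as Hard as the Largest Definable Grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hardness proofs for monadic second-order model checking, whether on paths or on
graphs of large width, use a short formula to set up a large workspace inside
the input graph. We prove that for counting MSO logic (CMSO) this is the only
source of hardness. There is an elementary function $a$ such that a sentence
$\phi$ can be decided on any colored $n$-vertex graph $G$ in time
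$2^{(g+2)^{a(|\phi|)}}n^{O(1)}$, where $g$ is the order of the largest grid that
a formula of length $a(|\phi|)$ defines in $G$. The graph may be dense and may
have any clique-width. Conversely, a definable grid of order $g$ encodes SAT on
$g$ variables.

Assuming that SAT needs circuits of size $2^{n^{\Omega(1)}}$, this gives three
dichotomies that hold for every class of graphs. They say exactly when CMSO
model checking on colorings of the class is possible in subexponential time, in
quasi-polynomial time, and in quasi-polynomial time with an elementary
dependence on the sentence. The algorithm is the usual dynamic program over a
rank decomposition, restricted to the types that occur. The work lies in showing
that it is slow only when a large grid is definable.
\end{abstract}

\section{Introduction}

Courcelle's theorem \cite{Courcelle} and its extension to clique-width
\cite{CMR} give efficient algorithms for all properties expressible in monadic
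second-order logic on graphs of bounded width. Together with the algorithm of
Oum and Seymour \cite{OS}, they decide a CMSO sentence $\phi$ on a graph of
rank-width $k$ in time $f(|\phi|,k)\,n^{O(1)}$. The function $f$ is a tower of
exponentials. The bound therefore says little when $\phi$ is long, and little
when $k$ grows with $n$, even as slowly as $\log\log n$.

Both weaknesses have been explained by lower bounds. Frick and Grohe \cite{FG}
showed that the tower is needed on words and trees. Lampis \cite{Lampis} showed
that it is needed even on uncolored paths, by constructing very short formulas
that compare the lengths of very long intervals. The tower has fixed height on
classes of bounded shrub-depth \cite{GH}, and every other hereditary class
interprets all paths \cite{Maehlmann}. Nearly tight worst-case bounds in terms
of treewidth and quantifier structure have recently been found \cite{Fine}. For
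growing width, Kreutzer \cite{Kreutzer} proved hardness on colored classes whose
treewidth is not polylogarithmic, under a constructibility condition. Related
results for subgraph-closed classes appear in \cite{KT,Ganian}. For dense
graphs, Courcelle and Oum \cite{CO} showed that all grids are definable in a
class of unbounded rank-width, though without polynomial bounds.

These results list barriers, but they do not say whether the list is complete.
Lampis asks how far meta-theorems can be pushed before they meet a barrier, and
Kreutzer asks for a property of graph classes that holds exactly when model
checking is tractable. Width is not such a property. A grid of order
$(\log n)^{1/3}$ padded with isolated vertices is handled by brute force. Now
take instead the grid with $n$ columns and $\log^{(j)}n$ rows, for a fixed $j$.
Its width is far smaller. Yet short lengths can be compared along its diagonals,
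and $j$ rounds of Lampis's construction extend the comparison to all lengths. A
fixed formula can then fold the first row into a grid of order about $\sqrt n$,
which makes the problem as hard as SAT.

We show that hardness always has this explanation. Let $\grid_r(G)$ be the order
of the largest grid that a CMSO formula of length at most $r$, with set
parameters, defines in $G$. Our main result (Theorem~\ref{thm:main}) is that
$\phi$ can be decided on every coloring of every graph $G$ in time
\[
2^{(g+2)^{a(|\phi|)}}\cdot n^{O(1)},\qquad g=\grid_{a(|\phi|)}(G),
\]
where $a$ is elementary. The bound involves no width parameter and no tower of
growing height. Such a tower appears only if the graph itself defines a grid
that large, as long paths do. An easy reduction gives a lower bound of
$2^{g^{\Omega(1)}}$ on the same graph, under a standard kind of circuit
hypothesis. So $g$ determines the logarithm of the running time up to a
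polynomial, graph by graph.

This yields dichotomies for arbitrary graph classes, with no closure or
constructibility condition (Corollary~\ref{cor:dich}). For example, every CMSO
sentence can be decided in quasi-polynomial time on the colorings of a class if
and only if every formula defines only grids of polylogarithmic order in it. If
the definable grids have order $(\log n)^{o(1)}$, then model checking is
fixed-parameter tractable, unconditionally. For first-order logic on hereditary
classes, the corresponding dividing line is monadic dependence, which is also a
condition on what formulas can define \cite{DMT24,DMT26}.

The algorithm is a familiar one: it computes logical types along a rank
decomposition and stores only those that occur, much as in \cite{LRS}. It can be
slow for two reasons. The rank-width may be large, or a cut of small rank may
carry many types. We extract a large grid in each case. Section~\ref{sec:count}
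develops the common tool, a way of counting with connectivity.
Section~\ref{sec:large} treats large rank-width. Section~\ref{sec:small}, the
core of the paper, treats cuts with many types. Ideas taken from earlier work
are credited where they are used.Three limits should be stated at the outset. The lower bounds allow arbitrary
vertex colors, as in \cite{Kreutzer,Ganian}, and rest on a non-uniform
hypothesis. Our grids are defined using parity, so the dichotomies concern CMSO
rather than plain MSO. Finally, because of the polynomial slack, we do not get
an exact criterion for polynomial time.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and may carry vertex colors (unary predicates).
CMSO is monadic second-order logic with quantification over vertices and vertex
sets, extended by atoms $|Y|\equiv i\pmod m$ with $m$ written in unary. We write
$[m]=\{1,\dots,m\}$, $\exp^{(0)}(x)=x$ and
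$\exp^{(i+1)}(x)=2^{\exp^{(i)}(x)}$. The \emph{trace} of a vertex $v$ on a set
$S$ is $N(v)\cap S$.

A formula $\psi(x,y,P_1,\dots,P_m)$ in the language of uncolored graphs
\emph{defines} a graph $J$ in $G$ if, for some choice of vertex sets
$P_1,\dots,P_m$, the relation that $\psi$ defines on $P_1$ is the edge relation
of a copy of $J$. We call the $P_i$ \emph{parameters}. Let $\grid_r(G)$ be the
largest $g$ such that a formula of length at most $r$ defines the $g\times g$
grid in $G$, or $0$ if there is none. This number ignores the colors of $G$,
since they can be supplied as parameters.

\paragraph{Cut-rank.}
Let $A$ be the adjacency matrix, over $GF(2)$, of a graph with vertex set $V$.
The \emph{cut-rank} $\rho(X)$ is the rank of $A[X,V\setminus X]$. The vertices
of $X$ have at most $2^{\rho(X)}$ traces on $V\setminus X$. The function $\rho$
is symmetric and submodular, and hence
\begin{align}
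\rho(Y\setminus Z)+\rho(Z\setminus Y)&\le\rho(Y)+\rho(Z),\label{eq:posi}\\
\rho(Y\cap Z)+\rho(Y\setminus Z)&\le\rho(Y)+2\rho(Z).\label{eq:split}
\end{align}
For \eqref{eq:split}, add the submodular inequalities for $Y,Z$ and for
$Y,V\setminus Z$, and use
$\rho(Y\cup Z)+\rho(Y\cup(V\setminus Z))\ge\rho(Y)$.

A \emph{rank decomposition} of width $k$ is a rooted binary tree with leaf set
$V$ in which the leaves below any node form a set of cut-rank at most $k$. The
least possible width is the \emph{rank-width}.

CMSO can say that $A[X,Y]$ is nonsingular: no nonempty set of its rows, and no
nonempty set of its columns, sums to zero. This forces $|X|=|Y|$. If $A[Y,Y]$ is
nonsingular, then \emph{pivoting} on $Y$ gives the graph in which distinct $u,v$
are adjacent when $A[Y',Y']$ is nonsingular for $Y'=Y\triangle\{u,v\}$. The
induced subgraphs of these graphs are the \emph{pivot-minors}. This agrees with
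the usual definition by pivots on edges and is transitive. One fixed formula
defines all pivot-minors of a graph (see also \cite{CO}). We use two published
results.

\begin{thm}[\cite{OS}]\label{thm:OS}
Given a graph of rank-width $k$, a rank decomposition of width at most $3k+1$
can be computed in time $2^{O(k)}n^{O(1)}$. A graph of rank-width greater than
$w$ has a set $W$ of $w$ vertices such that
$\rho(X)\ge\min(|X\cap W|,|W\setminus X|)$ for all $X$.
\end{thm}

\begin{thm}[{\cite[Section 5]{Oum}}]\label{thm:Oum}
Suppose that a graph has rank-width greater than $w\ge1$, while all its
pivot-minors with fewer vertices have rank-width at most $w$. Then every $X$
with $\rho(X)\le w$ satisfies
$\min(|X|,|V\setminus X|)\le(6^{\rho(X)}-1)/5$.
\end{thm}

\paragraph{Types.}
Fix a sentence $\phi$ and discard the colors that it does not mention. Rewrite
it in prenex form with set variables only, using the atoms $Y\subseteq Y'$,
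``some edge joins $Y$ and $Y'$'', and congruences. Let $\ell$ be the length of
the result, which is elementary in $|\phi|$. Let $q$ be the number of its
quantifiers, and let $M\le\ell!$ be a common multiple of its moduli.

Let $X$ be a vertex set whose vertices carry \emph{labels}, and let $\bar Y$ be
a tuple of $q-j$ subsets of $X$. We define the type $\tp_j(X,\bar Y)$, of
\emph{rank} $j$, by induction. For $j=0$ it is the set of true statements among
the following \emph{facts}:
\begin{quote}
$Y\not\subseteq Y'$;\quad some edge joins $Y$ and $Y'$;\quad
$|Y|\equiv i\pmod M$;\quad $Y$ contains a vertex with label $\alpha$.
\end{quote}
Here $Y,Y'$ range over the entries of $\bar Y$ and the colors restricted to $X$.
For $j>0$ we set
\[
\tp_j(X,\bar Y)=\{\tp_{j-1}(X,\bar YY): Y\subseteq X\}.
\]
The \emph{type of $X$} is $\tp_q(X)$. The truth of $\phi$ can be read from the
type of $V$. A type determines the corresponding type for any coarser labeling.

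The \emph{boundary labeling} of $X$ labels $v$ by $N(v)\setminus X$. Let $T(X)$
be the number of different types $\tp_j(X,\bar Y)$ under this labeling, over all
$j$ and $\bar Y$. It is determined by $\tp_q(X)$.

Suppose that $X$ is the disjoint union of $X_1,\dots,X_m$, and that all these
sets have their boundary labelings. Then $\tp_j(X,\bar Y)$ is a function of the
types $\tp_j(X_i,\bar Y\cap X_i)$. For $j=0$ this holds because the labels of
the $X_i$ determine the edges between them and the labels of $X$. For higher
ranks it follows by induction. For two sets, the function $\otimes$ satisfies
\begin{equation}\label{eq:comp}
\tau_1\otimes\tau_2=\{\sigma_1\otimes\sigma_2:
\sigma_1\in\tau_1,\ \sigma_2\in\tau_2\}.
\end{equation}

\paragraph{Conventions.}
In Sections~\ref{sec:count}--\ref{sec:small} the sentence $\phi$ and a colored
graph $G$ are fixed. A number is \emph{bounded} if it is at most an elementary
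function of $\ell$ that does not depend on $G$. A relation is \emph{definable}
if a formula of bounded length defines it with parameters. We fix an integer
$\gamma\ge2$ and make the following assumption.
\begin{quote}
\emph{The $\gamma\times\gamma$ grid is not definable in $G$, and hence not in
any pivot-minor of $G$.}
\end{quote}
Formally, all formulas that our proofs construct have length at most some
elementary $r(\ell)$ that does not depend on $\gamma$ or $G$, and we take
$\gamma=\grid_{r(\ell)}(G)+2$. For $x_i\ge 1$, we write $\poly(x_1,\dots,x_m)$
for a quantity that is at most $(\gamma x_1\cdots x_m)^e$ with $e$ bounded.
Thus $\poly(1)$ means a bounded power of $\gamma$.

Over $4^s$ labels, where $s\ge1$, there are at most
$2\ell^2+\ell\cdot\ell!+\ell4^s\le\exp^{(\ell+3)}(s)$ facts. So there are at
most $\exp^{(2\ell+4)}(s)$ types of each rank. From now on, $s$ is the largest
positive integer with $\exp^{(2\ell+4)}(s)\le\gamma$, or $s=0$ if there is none.
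Put
\[
c=2\ell+8,\qquad b=2\gamma^2 .
\]
We will use three consequences of these choices. First, $6^s\le\gamma$. Second,
$\exp^{(c-2)}(s+1)\ge b$. Third, if $s\ge1$, then there are at most $\gamma$
types of each rank over any $4^s$ labels.

\section{Counting with Connectivity}\label{sec:count}

To define a large grid, a short formula must tell many objects apart. Our tool
for this has two ingredients. In a highly connected region, linear algebra lets
us compare numbers up to $s$. Nested partitions then gain one exponential per
level, as in the tree encodings of numbers in \cite{FG,Lampis}. Throughout this
section $H$ is a pivot-minor of $G$, and $V,A,\rho$ refer to $H$.

\subsection{Comparing Small Sets}

The first lemma is a form of Tutte's linking theorem (compare \cite{Oum}). We
derive it from Rado's theorem \cite{Rado}: a finite family of sets of vectors
has linearly independent representatives if every $j$ of the sets together span
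a space of dimension at least $j$.

\begin{lem}\label{lem:link}
Let $Z,Z'$ be disjoint sets of size $l$ such that $\rho(X)\ge l$ whenever
$Z\subseteq X\subseteq V\setminus Z'$. Then $A[Z\cup Y,Z'\cup Y]$ is nonsingular
for some $Y\subseteq V\setminus(Z\cup Z')$.
\end{lem}

\begin{proof}
Let $R=V\setminus(Z\cup Z')$, and let $a_v$ be column $v$ of $A$ restricted to
the rows $Z\cup R$. Consider the sets $\{a_v\}$ for $v\in Z'$ and $\{a_v,e_v\}$
for $v\in R$, where $e_v$ is a unit vector. For $Z''\subseteq Z'$ and
$R'\subseteq R$, the sets indexed by $Z''\cup R'$ span a space of dimension
\[
|R'|+\operatorname{rank}A[Z\cup(R\setminus R'),Z''\cup R']
\ge|R'|+l-|Z'\setminus Z''|=|R'|+|Z''|.
\]
So there are independent representatives, and they form a basis. Let $Y$ consist
of those $v\in R$ for which $a_v$ was chosen. Deleting the unit columns and
their rows leaves $A[Z\cup Y,Z'\cup Y]$.
\end{proof}

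A \emph{tangle of order $s$} is a family of sets of cut-rank less than $s$,
called \emph{small}, with two properties. If $\rho(X)<s$, then $X$ or its
complement is small. No three small sets cover $V$. It follows that
\begin{itemize}
\item[$(*)$] a set of cut-rank less than $s$ that lies in the union of two small
sets is small.
\end{itemize}
A set is \emph{large} if it has at least $s$ vertices and lies in no small set.
A set $Z$ is \emph{free} if no small set $X\supseteq Z$ has $\rho(X)<|Z|$. When
$s=0$, the empty family is a tangle and all sets are large. The next lemma is
the standard matroid argument for tangles \cite{RS}.

\begin{lem}\label{lem:free}
A large set contains a free set of each size $l\le s$. Two disjoint free sets of
the same size $l\le s$ satisfy the hypothesis of Lemma~\ref{lem:link}.
\end{lem}

\begin{proof}
Let $R$ be large. The empty set is free. Suppose that $Z\subseteq R$ is free of
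size $l<s$, but that no $Z\cup\{v\}$ with $v\in R\setminus Z$ is free. Then each
such $v$ has a small set $X_v\supseteq Z\cup\{v\}$ with $\rho(X_v)\le l$, and
there is at least one such $v$. Let $X\supseteq Z$ be a maximal small set of
cut-rank at most $l$, and pick $v\in R\setminus X$. By $(*)$ and the freeness of
$Z$, we have $\rho(X\cap X_v)\ge l$. Submodularity gives
$\rho(X\cup X_v)\le l$. So $X\cup X_v$ is small by $(*)$, which contradicts the
choice of $X$.

For the second claim, suppose that $Z\subseteq X\subseteq V\setminus Z'$ and
$\rho(X)<l$. Then $X$ or its complement is small, so $Z$ or $Z'$ is not free.
\end{proof}

\subsection{From Hierarchies to Grids}

A \emph{hierarchy} of depth $d$ and branching $m$ is a family of disjoint
nonempty vertex sets $R_u$, $u\in[m]^d$, called its \emph{leaves}. A \emph{node}
of depth $i$ is the union of the leaves whose indices have a given prefix of
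length $i$. The hierarchy is \emph{definable} if, for each $i$, the relation of
lying in the same node of depth $i$ is definable. A sub-hierarchy of a definable
hierarchy is definable, using one more parameter.

\begin{lem}\label{lem:count}
If $H$ has a tangle of order $s$, then no definable hierarchy of depth $c$ and
branching $b$ has only large leaves.
\end{lem}

\begin{proof}
Suppose that one does. We define the $\gamma\times\gamma$ grid. We will choose a
free set of size at most $s$ in each leaf and declare some nodes \emph{active}.
One parameter holds the union of the free sets, and one parameter for each depth
holds the union of the active nodes. The \emph{value} of a leaf is the size of
its free set. The value of any other node is the set of values of its active
children.

Equality of the values of two different nodes of the same depth is definable.
For leaves with free sets $Z,Z'$, we say that $A[Z\cup Y,Z'\cup Y]$ is
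nonsingular for some $Y$ disjoint from $Z\cup Z'$. This forces $|Z|=|Z'|$, and
the converse holds by Lemmas~\ref{lem:link} and~\ref{lem:free}. For other nodes,
we say that every active child of either one has the same value as some active
child of the other. The length of the formula stays bounded over the $c$ levels.

A leaf can be given any of $s+1$ values. If the children of a node can be given
any of $m\le b$ values, then the node can be given any of $2^m$ values. Since
$\exp^{(c-2)}(s+1)\ge b$, there are $b$ values that can be given to any node of
depth $2$. Use them as names for the fewer than $b$ edges of the grid. Choose a
node of depth $1$ for each vertex of the grid, and give it the set of names of
the incident edges. Two of these nodes correspond to adjacent vertices exactly
when they have active children of equal value. Representing each node by one of
its vertices, we have defined the grid, a contradiction.
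\end{proof}

Often we will have no tangle at hand, only a set $X$ of moderate cut-rank whose
subsets communicate a lot with the outside. A \emph{piece} of $X$ is a subset of
$X$ that is a single vertex or has cut-rank less than $2s$. For $R\subseteq X$,
let $\nu_X(R)$ be the least number of pieces of $X$ that cover $R$. This
function is monotone and subadditive. The splitting argument below is in the
style of well-linked decompositions \cite{Chuzhoy}.

\begin{lem}\label{lem:pieces}
Let $\rho(X)\le k$, where $k\ge1$. There is no definable hierarchy of depth $c$
and branching $bk$ in which every leaf $R$ satisfies $R\subseteq X$ and
$\nu_X(R)>k(s+3)$.
\end{lem}

\begin{proof}
Start with the partition $\{X\}$. Suppose that for some part $Y$ and some $Z$
with $\rho(Z)<s$, both $Y\cap Z$ and $Y\setminus Z$ have cut-rank at least $2s$.
Then replace $Y$ by these two sets, and repeat. By \eqref{eq:split}, the sum of
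$\rho(Y)-2(s-1)$ over all parts never increases. If a split happens at all, then
$s\ge1$, this sum is at most $k$, and every part contributes at least $2$. So we
end with at most $k$ parts.

Given a hierarchy as in the statement, assign to each leaf $R$ a part $Y$ with
$\nu_X(R\cap Y)>s+3$. Applying the pigeonhole principle from the leaves upwards,
we find a sub-hierarchy of branching $b$ whose leaves are all assigned the same
part $Y$.

Call $Z$ small if $\rho(Z)<s$ and $\rho(Y\cap Z)<2s$. Since $Y$ was not split,
every set of cut-rank less than $s$ is small or has a small complement. Each
small set meets $Y$ in a piece. As $\nu_X(Y)>3$, no three small sets cover $V$,
so we have a tangle. The leaves of the sub-hierarchy are large in it, because
$\nu_X(R\cap Y)>s+3$. This contradicts Lemma~\ref{lem:count}.
\end{proof}

\subsection{Distinguishable Sets}

Hierarchies arise whenever a few tests distinguish many objects.

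\begin{lem}\label{lem:trie}
Let $h\ge1$ and $m\ge2$, and let $\mathcal F$ be a family of at least $(2hm)^d$
distinct subsets of a set $\Sigma$ with $|\Sigma|\le h$. There are members
$\tau_u\in\mathcal F$, $u\in[m]^d$, and sets
$\Sigma_1,\dots,\Sigma_d\subseteq\Sigma$ such that
$\tau_u\cap\Sigma_i=\tau_v\cap\Sigma_i$ if and only if $u$ and $v$ have a common
prefix of length $i$.
\end{lem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Order $\Sigma$. An
\emph{$i$-class} consists of the members with a given intersection with the
first $i$ elements. It is \emph{crowded} if it has at least $m$ members. The
$0$-class is crowded and the $|\Sigma|$-classes are not. So every member lies,
for some $i<|\Sigma|$, in a crowded $i$-class and in an uncrowded $(i+1)$-class.
A crowded $i$-class accounts for fewer than $2m$ members in this way. Hence for
some $i$ there are at least $|\mathcal F|/(2hm)$ crowded $i$-classes.

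Apply the induction hypothesis to the subsets of the first $i$ elements that
correspond to these classes. Choose $m$ members from each selected class, and
put $\Sigma_d=\Sigma$.
\end{proof}

\begin{lem}\label{lem:dist}
Let $k,K,h\ge1$. Let $X$ be a set with $\rho(X)\le k$, partitioned into nonempty
sets $C_1,\dots,C_d$ so that every piece of $X$ meets at most $K$ of them. Let
$\tau_1,\dots,\tau_d$ be distinct subsets of a set $\Sigma$ with
$|\Sigma|\le h$. Suppose that for every $\Sigma'\subseteq\Sigma$ the relation
\[
\{(x,y): x\in C_i,\ y\in C_j,\ \tau_i\cap\Sigma'=\tau_j\cap\Sigma'\}
\]
is definable. Then $d\le\poly(k,K,h)$.
\end{lem}

\begin{proof}
Let $m=bkK(s+4)$. If $d\ge(2hm)^{c+1}$, then Lemma~\ref{lem:trie} gives a
definable hierarchy of depth $c+1$ and branching $m$ whose leaves are among the
$C_i$. Each node $R$ of depth $c$ is a union of $m$ of these sets, so
$\nu_X(R)\ge m/K>k(s+3)$. Taking these nodes as leaves contradicts
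Lemma~\ref{lem:pieces}.
\end{proof}

\begin{cor}\label{cor:traces}
The vertices of $H$ have at most $\poly(|S|+1)$ traces on any set $S$.
\end{cor}

\begin{proof}
Let $X$ be a set of vertices outside $S$ with distinct traces, and work in
$H[X\cup S]$. There $\rho(X)\le|S|$, and a piece of $X$ has at most
$4^s\le\gamma$ vertices. Apply Lemma~\ref{lem:dist} to the partition into single
vertices, with $\Sigma=S$ and the traces as the $\tau_i$. The vertices of $S$
add at most $|S|$ further traces.
\end{proof}

\section{Large Rank-Width}\label{sec:large}

We now rule out the first reason for the algorithm to be slow. We need the bound
to be polynomial, so we cannot use the grid theorem for binary matroids on which
\cite{CO} relies.

\begin{thm}\label{thm:width}
The rank-width of $G$ is at most $\poly(1)$.
\end{thm}

Suppose that the rank-width exceeds $w$, where $w\ge3\gamma$ is a bounded power
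of $\gamma$ to be fixed later. Let $H$ be a pivot-minor of $G$ with the fewest
vertices subject to having rank-width greater than $w$. In this section
$V,A,\rho$ refer to $H$. We have $|V|>3\cdot6^s$. By Theorem~\ref{thm:Oum}, the
sets $X$ with $\rho(X)<s$ and $|X|\le6^s$ form a tangle of order $s$. Every set
of at least $b$ vertices is large in it. So Lemma~\ref{lem:count} gives:
\begin{itemize}
\item[$(**)$] $H$ has no definable hierarchy of depth $c+1$ and branching $b$.
\end{itemize}
In particular, no linear order on $L=b^{c+1}$ vertices is definable, since
parameters could cut it into nested intervals.

Let $W$ be the set of $w$ vertices given by Theorem~\ref{thm:OS} for $H$. Any
two disjoint subsets of $W$ of equal size satisfy the hypothesis of
Lemma~\ref{lem:link}. Our plan is to build a hierarchy inside $W$. We first show
that subsets of $W$ can be linked using few vertices. We then make the union of
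several linkages sparse, by a definable change of low rank, and use its paths to
collect vertices of $W$ into groups.

\begin{lem}\label{lem:short}
Let $Z,Z'\subseteq W$ be disjoint sets of size $N$. There is a set $Y$, disjoint
from both, such that $A[Z\cup Y,Z'\cup Y]$ is nonsingular and $|Y|\le NL$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:link}, we can choose a minimal $Y$ for which
$B=A[Z\cup Y,Z'\cup Y]$ is nonsingular. By Jacobi's identity, a square submatrix
of $B^{-1}$ is nonsingular exactly when the complementary submatrix of $B$ is.
Hence $B^{-1}[Y',Y']$ is singular for every nonempty $Y'\subseteq Y$.

Let $D$ be the digraph on $Y$ with adjacency matrix $B^{-1}[Y,Y]$. It is
acyclic, because a shortest directed cycle would induce a permutation matrix. It
is definable, because $B^{-1}(u,v)=1$ exactly when deleting row $v$ and column
$u$ from $B$ leaves a nonsingular matrix. Reachability linearly orders the
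vertices of any directed path, so every directed path has fewer than $L$
vertices.

Let $Y_j$ be the set of vertices from which the longest path has $j$ vertices.
The submatrix of $B^{-1}$ with rows $\bigcup_{i\le j}Y_i$ and columns
$\bigcup_{i\ge j}Y_i$ is zero, and it has $|Y|+|Y_j|$ rows and columns in total.
In a nonsingular matrix of order $N+|Y|$, this total is at most $N+|Y|$. So
$|Y_j|\le N$ for all $j$, and $|Y|\le NL$.
\end{proof}

The next proof replaces each row of the adjacency matrix by its difference from
a similar row. This is a standard device for graphs with few traces; see for
example \cite{LS}.

\begin{lem}\label{lem:groups}
For each $m\ge1$ there is a number $\mu(m)\le\poly(m)$ with the following
property. Every $U\subseteq W$ with $|U|\ge\mu(m)$ contains $m$ disjoint sets of
size $b$ that form a definable partition of their union.
\end{lem}

\begin{proof}
Put $\kappa=3bL$, $z=4b^2\kappa$ and $\varepsilon=1/(16mzb\kappa)$. We will
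choose $N\le\poly(m)$ below and set $\mu(m)=(b+1)N$. Take disjoint sets
$U_0,\dots,U_b\subseteq U$ of size $N$. For $i\in[b]$, let $Y_i$ be given by
Lemma~\ref{lem:short} for $U_0,U_i$. The union $Q$ of all the $U_i$ and $Y_i$
has at most $\kappa N$ vertices.

Sample $\lceil(2/\varepsilon)\ln|Q|\rceil$ vertices of $Q$ at random, obtaining a
set $S$. By a union bound we can choose $S$ so that, whenever two vertices of
$Q$ have the same trace on $S$, their neighborhoods in $Q$ differ in at most
$\varepsilon|Q|$ vertices. By Corollary~\ref{cor:traces}, the number $p$ of
traces on $S$ is at most $\poly(m,\log N)$. We can therefore fix
$N\le\poly(m)$ in advance so that
\[
p\le N/(4b)\qquad\text{and}\qquad N\ge16mzb .
\]

Choose a representative in $Q$ for each trace that occurs in $Q$, and let
$\pi(u)$ be the representative with the same trace as $u$. For $u,v\in Q$ let
\[
A'(u,v)=A(u,v)+A(\pi(u),v).
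\]
The digraph with matrix $A'$ is definable, and its out-degrees are at most
$\varepsilon\kappa N$. Moreover, $A'$ differs from $A[Q,Q]$ by a matrix of rank
at most $p$.

Fix $i\in[b]$. The matrix $A'[U_0\cup Y_i,U_i\cup Y_i]$ has rank at least
$N+|Y_i|-p$, so it has that many nonzero entries in distinct rows and columns.
Starting from the vertices of $U_0$ and following the corresponding arcs, we
obtain $N$ disjoint directed paths. Each ends in $U_i$ or at one of at most $p$
unused rows. At most $N/(4b)$ of the paths have more than $4b\kappa$ vertices.
So all but $N/(2b)$ of the paths end in $U_i$ and have at most $4b\kappa$
vertices.

It follows that at least $N/2$ vertices $x\in U_0$ have such a path for every
$i\in[b]$. Let $K_x$ be the union of these $b$ paths. It is weakly connected,
has at most $z$ vertices, and contains at least $b$ vertices of $U$. Every
vertex lies in at most $b$ of the sets $K_x$.

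Say that $x$ \emph{hits} $x'$ if $K_{x'}$ contains a vertex of $K_x$ or an
out-neighbor of one. Each $x$ hits at most
$zb(1+\varepsilon\kappa N)\le N/(8m)$ vertices, itself included. A digraph on
$n'$ vertices with out-degrees at most $\Delta$ has an independent set of size at
least $n'/(2\Delta+1)$. So there are $m$ vertices $x$ none of which hits
another. Their sets $K_x$ are exactly the weak components of the digraph induced
on their union, and therefore form a definable partition. Keep $b$ vertices of
$U$ from each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $m_0=1$ and $m_{i+1}=\mu(m_i)$, and take $w=\max(3\gamma,m_{c+1})$. Since
$c=O(\ell)$, this is $\poly(1)$. Lemma~\ref{lem:groups} gives $m_c$ groups of
size $b$ in $W$. Choose a representative from each, and apply the lemma to the
representatives to get $m_{c-1}$ groups. Continue in this way. After $c+1$ steps
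we have one group. In each step, the map from a vertex to the representative of
its group is definable. Composing these maps gives a definable hierarchy of
depth $c+1$ and branching $b$, contrary to $(**)$.
\end{proof}

\section{Small Rank-Width}\label{sec:small}

A cut of rank $k$ can carry a number of types that is a tower of exponentials in
$k$. This section shows that, in the absence of large definable grids, all but
one of these exponentials disappear.

\begin{thm}\label{thm:types}
Let $X$ be the set of leaves below a node in a rank decomposition of $G$ of
width at most $k$, where $k\ge1$. Then $T(X)\le2^{\poly(k)}$.
\end{thm}

We first discard all vertices that are not needed for the type of $X$. Choose a
minimal $X'\subseteq X$ that has the same type as $X$ under the labeling
$v\mapsto N(v)\setminus X$, and let $H=G-(X\setminus X')$. From now on
$V,A,\rho$ refer to $H$. The labeling above is the boundary labeling of $X'$ in
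$H$, so it suffices to bound $T(X')$ in $H$.

We will show that $X'$ is covered by few pieces. Otherwise, the decomposition
lets us cut $X'$ into many parts that each need many pieces, then cut those
parts again, and so on. This is a hierarchy, but it need not be definable. What
we can define is a refinement of each partition. The danger is that this
refinement breaks the parts into tiny fragments, and the minimality of $X'$ is
what prevents it.

\subsection{Defining a Refinement}

Recovering a partition from traces on a small set is a theme of \cite{BDG}. We
need a version in which the formula does not depend on the number of parts or on
their cut-ranks.

\begin{lem}\label{lem:flip}
Let $V$ be partitioned into $m$ parts of cut-rank at most $k'$, where $k'\ge1$.
There are a set $S$ with $|S|\le mk'$, a labeling $\lambda$ of $V$, a symmetric
$\{0,1\}$-valued function $F$ on pairs of labels, and a graph $H'$ on $V$ such
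that:
\begin{enumerate}
\item $\lambda(v)$ consists of the trace of $v$ on $S$ and one more bit;
\item distinct $u,v$ are adjacent in $H'$ if and only if
$A(u,v)\ne F(\lambda(u),\lambda(v))$;
\item $H'$ is definable, and each of its components lies within one part.
\end{enumerate}
\end{lem}

\begin{proof}
For each part $P$, put into $S$ at most $k'$ vertices of $P$ whose rows span the
row space of $A[P,V\setminus P]$. Then:
\begin{itemize}
\item[$(\dagger)$] if $u,u'$ have the same trace on $S$, and the part of $v$
contains neither of them, then $A(u,v)=A(u',v)$.
\end{itemize}
If the vertices with some trace meet exactly two parts, use the extra bit to
separate the two parts. Otherwise set the bit to $0$. Now each label class meets
either one part or at least three.

Call $(u,v)$ a \emph{cross pair} if $u$ and $v$ lie in different parts. Let
$(u,v)$ and $(u',v')$ be cross pairs with $\lambda(u)=\lambda(u')$ and
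$\lambda(v)=\lambda(v')$. Some $u''$ with the label of $u$ lies outside the
parts of $v$ and $v'$. Indeed, if the label class meets one part we can take
$u''=u$, and otherwise it meets at least three. By $(\dagger)$,
\[
A(u,v)=A(u'',v)=A(u'',v')=A(u',v').
\]
So the adjacency of a cross pair depends only on its labels.

From each label class choose one representative if it meets one part, and three
representatives in different parts otherwise. Let $F(\alpha,\beta)$ be the
majority value of $A$ over the $1$, $3$ or $9$ pairs of representatives of
$\alpha$ and $\beta$. With $3$ or $9$ pairs, at most a third are not cross
pairs. With one pair, either it is a cross pair or there is no cross pair with
these labels. Thus $A(u,v)=F(\lambda(u),\lambda(v))$ for every cross pair, and
the graph $H'$ given by item~2 has no edges between different parts. It is
definable from three parameters: $S$, the set of vertices with bit $1$, and the
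set of representatives.
\end{proof}

\subsection{The Refinement Has Few Components}

By item~2, adjacency in $H$ between different components of $H'$ is a function
of the labels. So if many components have the same type, some of them can be
deleted. Deleting repeated subtrees is the method of \cite{GH}. We need a
threshold that is adapted to the type, so that copies which cannot be deleted
can instead be told apart.

A \emph{chain} of a type $\tau$ of rank $j$ is a sequence
$\tau=\sigma_j\ni\sigma_{j-1}\ni\dots\ni\sigma_0$ of types. Let $\ch(\tau)$ be
the number of chains, and put $\theta(\tau)=(2+jM)\,\ch(\tau)$. Then $\theta=2$
in rank $0$, and in higher ranks
\begin{equation}\label{eq:theta}
\theta(\tau)\ge\sum_{\sigma\in\tau}(\theta(\sigma)+M).
\end{equation}

\begin{lem}\label{lem:copies}
Let $\mathcal D$ be a family of disjoint labeled vertex sets, such that
adjacency between different members is a fixed function of the labels. If at
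least $\theta(\tau)+M$ members have type $\tau$, then removing $M$ of these does
not change the type of the union.
\end{lem}

\begin{proof}
Write $x\sim_\sigma y$ if $x=y$, or if $x,y\ge\theta(\sigma)$ and
$x\equiv y\pmod M$. This relation is compatible with addition. We prove the
following by induction on $j$. Take two subfamilies of $\mathcal D$, and equip
each member of each with $q-j$ subsets. Suppose that, for every type $\sigma$ of
rank $j$, the numbers of members of type $\sigma$ on the two sides are related
by $\sim_\sigma$. Then the two unions have the same type of rank $j$. The lemma
is the case $j=q$.

For $j=0$, the facts about a union are determined by which types occur, which
occur at least twice, and their multiplicities modulo $M$.

For $j>0$, let one more subset be chosen on one side. We answer on the other
side, treating each type $\tau$ of rank $j$ separately. A member of type $\tau$
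can be extended to have any type $\sigma\in\tau$. If both sides have equally
many members of type $\tau$, we copy the resulting types. Otherwise both have at
least $\theta(\tau)$. By \eqref{eq:theta}, some $\sigma^*\in\tau$ is then
obtained at least $\theta(\sigma^*)$ times. For every other $\sigma\in\tau$, we
produce $\sigma$ the least number of times that is $\sim_\sigma$-related to its
count on the first side. This number is less than $\theta(\sigma)+M$. We give
the remaining members type $\sigma^*$. By \eqref{eq:theta} there are at least
$\theta(\sigma^*)$ of them, and their number has the right residue.

Summing over $\tau$, we can apply the induction hypothesis. The argument is
symmetric in the two sides, so the types of the unions are equal.
\end{proof}

\begin{lem}\label{lem:few}
In Lemma~\ref{lem:flip}, suppose that $X'$ is a union of parts. Then $H'$ has at
most $\poly(m,k')$ components inside $X'$.
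\end{lem}

\begin{proof}
Let $p$ be the number of labels. By Corollary~\ref{cor:traces},
$p\le\poly(m,k')$. At most $mk'$ components meet $S$. Let $\mathcal D$ be the
family of components inside $X'$ that avoid $S$. Types in this proof are taken
in $H$ with the labeling $\lambda$.

Let $d_j$ be the largest number of members of $\mathcal D$ that can be equipped
with $q-j$ subsets each so as to have pairwise distinct types of rank $j$. We
first bound $|\mathcal D|$ in terms of the $d_j$, and then bound the $d_j$.

\emph{Step 1: using minimality.} On $X'$, the labeling $\lambda$ determines the
boundary labeling. By Lemma~\ref{lem:copies}, applied to all components inside
$X'$, and by the minimality of $X'$, the number $n_\tau$ of members of
$\mathcal D$ of type $\tau$ satisfies
\[
n_\tau<\theta(\tau)+M\le(2+(q+1)M)\,\ch(\tau).
\]
Select $\min(n_\tau,\ch(\tau))$ members of each type $\tau$, and assign distinct
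chains of $\tau$ to them. A selected member $C$ has subsets $Y_1,\dots,Y_q$ for
which its chain is
\[
\tp_q(C),\ \tp_{q-1}(C,Y_1),\ \dots,\ \tp_0(C,Y_1,\dots,Y_q).
\]
The entries of rank $j$ take at most $d_j$ values, and all the chains are
distinct. Hence
\[
|\mathcal D|\le(2+(q+1)M)\,d_0d_1\cdots d_q .
\]

\emph{Step 2: pieces meet few components.} Let $C_1,\dots,C_d\in\mathcal D$ be
equipped with subsets that give them distinct types of some rank $j$. Let $X^*$
be their union. By item~2 of Lemma~\ref{lem:flip}, $\rho(X^*)\le p$. We claim
that a piece $Y$ of $X^*$ meets at most $K=p+2s+\gamma$ of the $C_i$.

This is clear for a single vertex, so assume that $\rho(Y)<2s$. The cut-rank of
$Y$ in $H'$ is at most $p+2s$. It is also at least the number of components of
$H'$ that $Y$ meets without containing them. So there are at most $p+2s$ such
components. Since $Y$ avoids $S$, its vertices have at most
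$2\cdot2^{2s-1}=4^s$ labels. There are at most $\gamma$ types of rank $j$ over
these labels, so $Y$ contains at most $\gamma$ of the $C_i$. This proves the
claim.

\emph{Step 3: induction on the rank.} Components and equality of labels are
definable. Equality of the types of two components, equipped with tuples of
subsets, is therefore definable too. In rank $0$ we compare the facts, and in
higher ranks we say that each further subset of one component is matched by a
further subset of the other. Since components are disjoint, a tuple of subsets
for each of them can be stored in a single tuple of parameters.

For $j=0$, take $d_0$ components with distinct types. These types are subsets of
the set $\Sigma$ of all facts, and $|\Sigma|\le\poly(p)$. Agreement on any
$\Sigma'\subseteq\Sigma$ is definable. The facts of $\Sigma'$ that mention no
label are written into the formula. For each variable or color $Y$, one
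parameter marks the label classes $\alpha$ for which the fact about $Y$ and
$\alpha$ belongs to $\Sigma'$. By Step~2 and Lemma~\ref{lem:dist},
$d_0\le\poly(p)$.

For $j>0$, take $d_j$ components $C_i$ with distinct types $\tau_i$ of rank $j$.
Choose a maximal matching between these components and types of rank $j-1$, in
which $C_i$ may be matched to any $\sigma\in\tau_i$. Let $\Sigma$ be the set of
matched types. Equip each matched component with a further subset that realizes
its partner. These components now have distinct types of rank $j-1$, so
$|\Sigma|\le d_{j-1}$. By maximality, $\tau_i\subseteq\Sigma$ for every
unmatched $C_i$.

A set $\Sigma'\subseteq\Sigma$ can be specified by marking the components that
are matched to its elements. A formula can test whether the type stored in a
marked component belongs to $\tau_i$, by quantifying over one more subset of
$C_i$. So agreement on $\Sigma'$ is definable. Step~2 and Lemma~\ref{lem:dist},
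applied to the unmatched components, give
\[
d_j\le d_{j-1}+\poly(p,d_{j-1}+1).
\]
As $q\le\ell$, it follows that $d_j\le\poly(p)$ for all $j$. Step~1 completes
the proof.
\end{proof}

\subsection{Counting Types}

\begin{lem}\label{lem:cover}
The set $X'$ is covered by $\poly(k)$ of its pieces.
\end{lem}

\begin{proof}
Write $\nu=\nu_{X'}$ and $\beta=bk$. Restricted to $V$, the leaf sets of the
nodes of the rank decomposition still have cut-rank at most $k$. Let
$m=\beta^c+2$, and let $D\le\poly(k)$ be the bound of Lemma~\ref{lem:few} for at
most $m$ parts of cut-rank at most $mk$. Suppose that
\[
\nu(X')>(2\beta D)^c\,k(s+3).
\]
For $i=0,\dots,c$ we construct $\beta^i$ disjoint sets that form a definable
partition of their union, each with
$\nu\ge\nu(X')/(2\beta D)^i$. Each set of stage $i$ will contain $\beta$ sets of
stage $i+1$. Stage $0$ consists of $X'$.

Let $R$ be a set of stage $i<c$, and put $t=\nu(R)/(2\beta)\ge1$. Choose a
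lowest node of the decomposition such that the vertices of $R$ below it form a
set with $\nu\ge t$. This set has $\nu\le2t$, because the node is a leaf or has
two children. Remove the set from $R$ and repeat. By subadditivity we can do
this $\beta$ times. We obtain sets $R_1,\dots,R_\beta\subseteq R$ with
$\nu(R_j)\ge t$, and $\beta$ nodes. Any two of the $R_j$ are separated by the
leaf set of one of these nodes.

Do this for all sets of stage $i$. The leaf sets of all the chosen nodes,
together with $X'$, form a laminar family of at most $\beta^c+1$ sets. They cut
$V$ into at most $m$ parts, each of cut-rank at most $mk$ by symmetry and
submodularity. Apply Lemma~\ref{lem:flip} to this partition. The graph $H'$ has
at most $D$ components inside $X'$. So each $R_j$ meets some component in a set
with $\nu\ge t/D$. These intersections are the sets of stage $i+1$.

For a fixed $R$, the $\beta$ components are distinct, because no part meets two
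of the $R_j$. Hence two vertices in the union of stage $i+1$ lie in the same set
exactly when they lie in the same set of stage $i$ and in the same component of
$H'$. This is definable.

The sets of stage $c$ are the leaves of a definable hierarchy of depth $c$ and
branching $bk$, and each has $\nu>k(s+3)$. This contradicts
Lemma~\ref{lem:pieces}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
Take a cover of $X'$ by $\poly(k)$ pieces, with total size as small as possible.
The pieces are disjoint. Indeed, a single vertex that lies in another piece
could be dropped. If two pieces $Y,Z$ of cut-rank less than $2s$ intersect, then
by \eqref{eq:posi} we could replace $Y$ by $Y\setminus Z$ or $Z$ by
$Z\setminus Y$.

Give each piece its boundary labeling. A single vertex has at most $2^q$ types
of each rank. Any other piece has at most $4^s$ labels, and so at most $\gamma$
types of each rank. The types of the pieces determine the types of $X'$.
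Therefore
\[
T(X)=T(X')\le(q+1)\max(\gamma,2^q)^{\poly(k)}\le2^{\poly(k)}.\qedhere
\]
\end{proof}

\section{Upper and Lower Bounds}\label{sec:main}

\begin{thm}\label{thm:main}
There are an elementary function $a$ and an algorithm which, given a colored
$n$-vertex graph $G$ and a CMSO sentence $\phi$, decides whether $G\models\phi$
in time
\[
2^{(g+2)^{a(|\phi|)}}\cdot n^{O(1)},\qquad\text{where }g=\grid_{a(|\phi|)}(G).
\]
\end{thm}

\begin{proof}
Compute a rank decomposition by Theorem~\ref{thm:OS}. For each node, with leaf
set $X$, we list the $T(X)$ types that occur under the boundary labeling. Each
type of positive rank is stored as a list of references to its elements. At a
leaf this is done by brute force. At a node with children $X_1,X_2$, we compute
$\tau_1\otimes\tau_2$ for all pairs of listed types of equal rank. We proceed by
increasing rank, using \eqref{eq:comp} and removing duplicates. Subsets of $X_1$
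and $X_2$ can be chosen independently, so the results are exactly the types that
occur for $X$. This takes time polynomial in $n$, $M$, $\ell$, $T(X_1)$ and
$T(X_2)$. At the root we evaluate $\phi$ on the type of the whole vertex set.

For the analysis, take $\gamma=\grid_{r(\ell)}(G)+2$ as in
Section~\ref{sec:prelim}. By Theorem~\ref{thm:width}, the decomposition has
width $\poly(1)$ and is found in time $2^{\poly(1)}n^{O(1)}$. By
Theorem~\ref{thm:types}, all lists have length at most $2^{\poly(1)}$. So the
running time is $2^{\gamma^{e(\ell)}}n^{O(1)}$ for an elementary function $e$.
Choose $a(|\phi|)$ to exceed both $r(\ell)$ and $e(\ell)$. The algorithm itself
never needs to know $\gamma$ or to find a grid.
\end{proof}

The converse is the familiar encoding of SAT in a grid. We use the following
hypothesis.
\begin{quote}
\textbf{(H)} There is $\delta>0$ such that, for all large $g$, every circuit that
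decides the satisfiability of CNF formulas with $g$ variables and $g$ clauses
has size at least $2^{g^\delta}$.
\end{quote}
It holds if the Exponential Time Hypothesis holds for circuits at all large
input lengths. We ask for hardness against circuits, and at all large lengths,
because in an arbitrary class the hard graphs may be rare and impossible to
find.

\begin{thm}\label{thm:lower}
For every formula $\psi$ of length $r$ there is a sentence $\phi_\psi$ of length
$O(r)$ with the following property. Suppose that $\psi$ defines the $g\times g$
grid in an $n$-vertex graph $G$, and that an algorithm decides $\phi_\psi$ on all
colorings of $G$ in time $t$. If (H) holds and $g$ is large, then
$t+n+r\ge2^{\Omega(g^\delta)}$.
\end{thm}

\begin{proof}
Turn the parameters of $\psi$ into colors. Add a color for the cells in even
rows, so that horizontal and vertical edges can be told apart. Given a CNF
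formula, color cell $(i,j)$ \emph{positive} if variable $j$ occurs positively in
clause $i$, and \emph{negative} if it occurs negatively. The sentence
$\phi_\psi$ asks for a union $P$ of columns such that every row has a positive
cell in $P$ or a negative cell outside $P$. It uses a constant number of copies
of $\psi$, and it holds exactly when the CNF formula is satisfiable. Each bit of
the coloring is a constant or a bit of the input. So the algorithm yields a
circuit of size $(t+n+r)^{O(1)}$ for the problem in (H).
\end{proof}

For a class $\C$ of graphs and $n\ge4$, let $g_r(n)$ be the maximum of
$\grid_r(G)$ over the graphs $G\in\C$ with at most $n$ vertices.

\begin{cor}\label{cor:dich}
Assume (H), and let $\C$ be any class of graphs. On the colorings of graphs from
$\C$:
\begin{enumerate}
\item Every CMSO sentence can be decided in time $2^{n^{o(1)}}$ if and only if
$g_r(n)\le n^{o(1)}$ for every $r$.
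\item Every CMSO sentence can be decided in quasi-polynomial time if and only if
$g_r(n)\le(\log n)^{O(1)}$ for every $r$.
\item CMSO model checking can be done in time $2^{(\log n)^{e(|\phi|)}}$ for
some elementary $e$ if and only if $g_r(n)\le(\log n)^{e'(r)}$ for some
elementary $e'$ and all $r,n$.
\end{enumerate}
\end{cor}

\begin{proof}
In each case the bound on $g_r$ gives the running time by
Theorem~\ref{thm:main}. Conversely, up to renaming there are finitely many
formulas $\psi$ of length at most $r$. Let $t(n)$ bound the time needed for
their sentences $\phi_\psi$ on graphs with at most $n$ vertices. By
Theorem~\ref{thm:lower}, $g_r(n)=O\big(\log(t(n)+n+r)\big)^{1/\delta}$.
Substituting the three running times gives the three bounds. In item~3 a single
algorithm is used for all $r$, so the hidden constant does not depend on $r$.
\end{proof}

\subsection*{Further Consequences}

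The upper bound needs no hypothesis, and it gives fixed-parameter algorithms on
classes whose rank-width may be unbounded.

\begin{cor}\label{cor:fpt}
If $g_r(n)\le(\log n)^{o(1)}$ for every $r$, then CMSO model checking on
colorings of $\C$ can be done in time $f(|\phi|)\,n^{O(1)}$ for some function
$f$. If $g_r(n)$ is bounded by an elementary function of $r$ alone, then $f$ can
be taken to be elementary.
\end{cor}

\begin{proof}
Under the first assumption, the exponential factor in Theorem~\ref{thm:main} is
at most $n$ once $n$ exceeds a threshold that depends on $\phi$. Under the
second, it is bounded by an elementary function of $|\phi|$.
\end{proof}

We also obtain a counterpart for dense graphs of the treewidth lower bound of
\cite{Kreutzer}.

\begin{cor}
Assume (H). If the rank-width of the $n$-vertex graphs in $\C$ is not bounded by
any power of $\log n$, then some CMSO sentence cannot be decided in
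quasi-polynomial time on colorings of $\C$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:width}, applied with any one fixed sentence, gives constants
$r_0,e_0$ such that every graph $G$ has rank-width at most
$(\grid_{r_0}(G)+2)^{e_0}$. Now apply item~2 of Corollary~\ref{cor:dich}.
\end{proof}

\section{Conclusions and Open Problems}

For CMSO on colored graphs, definable grids account both for the tower of
exponentials on graphs of small width and for the hardness of graphs of large
width. Up to a polynomial in the exponent, the standard dynamic program cannot
be improved on any graph class, assuming (H). To judge whether a class admits a
fast meta-theorem, it is therefore enough to ask which grids its graphs define.

Several questions remain. Corollaries~\ref{cor:dich} and~\ref{cor:fpt} do not
decide polynomial-time solvability when the definable grids have order
$(\log n)^{\Theta(1)}$. A first step would be to make the exponent of $g$ in
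Theorem~\ref{thm:main} independent of the sentence. We used parity to compare
small sets and to define pivot-minors and inverse matrices, and we have not
shown that it can be avoided when $\phi$ is a plain MSO sentence. It would also
be good to remove the colors from the lower bounds when the class is hereditary.
Finally, the statement of Theorem~\ref{thm:main} makes sense for relations of
any arity, while our proof depends on the cut-rank of a binary relation.

\end{document}
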